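# The stationary "true" self-avoiding walk with site or finite-range repulsion converges to the true self-repelling motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the original discrete-time "true" self-avoiding walk of Amit, Parisi and Peliti on $\mathbb Z$, and the finite-range self-repelling walks of Erschler, Tóth and Werner. Each walk is started from a stationary local time profile. For all interaction strengths, we prove convergence under $n^{2/3}$ scaling to the stationary true self-repelling motion, together with convergence of all moments.

## 1. Introduction

### The models

Let $X_n$ be a nearest-neighbour walk on $\mathbb Z$ with $X_0=0$. Given an initial profile with $\ell_0(0)=0$, put
$$\ell_n(x)=\ell_0(x)+\#\{0\le i<n:X_i=x\},\qquad H_n=\ell_n(X_n).$$

**(S) Site repulsion** [APP]. Fix $\beta>0$. The walk steps to $X_n\pm1$ with probability proportional to $\exp(-\beta\ell_n(X_n\pm1))$.

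**(E) Finite-range edge repulsion** [ETW]. Fix an even, finitely supported $\alpha:\mathbb Z\to\mathbb R$ with $\sum_y\alpha(y)\cos(yt)>0$ for all $t$. Let $\eta_n(x)$ be the local time of the edge $\{x,x+1\}$ minus that of $\{x-1,x\}$, including initial values. The walk steps to $X_n\pm1$ with probability proportional to $\exp(\mp\sum_y\alpha(y)\eta_n(X_n+y))$.

The two-parameter family of [ETW] has $\alpha(0)=a+b$ and $\alpha(\pm1)=a$. It belongs to (E) exactly when $-b/3<a<b$. Its endpoint $a=b$ is (S).

### Previous results

For nearest-edge repulsion, $\alpha=\alpha(0)\delta_0$, Tóth [T] proved the $n^{2/3}$ scaling. Tóth and Werner [TW] constructed the candidate limit, the *true self-repelling motion* (TSRM). Newman and Ravishankar [NR] proved convergence for a stationary lattice toy model. Tóth and Vető [TV] proved limit theorems for a continuous-time variant of (S).

Kosygina and Peterson [KP] proved the functional limit theorem for Tóth's walk. Kosygina, Marêché, Mountford and Peterson [KMMP] recently showed that joint Ray–Knight theorems, with merging points, imply functional limit theorems in considerable generality.

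In all these models the local time profile has an exact Markovian description in space. No such description is known for (S), or for (E) beyond nearest edges.

Erschler, Tóth and Werner [ETW, §§2.1, 2.4] conjectured TSRM behaviour throughout $-b/3<a\le b$. They found the stationary measure of (E) and suggested that the bound $EX_n^2\ge cn^{5/4}$ should be obtainable in stationarity. For the related stationary Brownian polymer, Tarrès, Tóth and Valkó [TTV] proved bounds of orders $t^{5/4}$ and $t^{3/2}$, in the Laplace-transform sense. To my knowledge, even the exponent $2/3$ was open for (S) and for (E) beyond nearest edges, in or out of stationarity.

### The result

For a configuration of "spins" $\omega\in\mathbb Z^{\mathbb Z}$, define:

| Model | $J$ | $v_x$ | $g_x(\omega)$ |
|---|---|---|---|
| (S) | $\beta\delta_0$ | $\delta_x+\delta_{x+1}$ | $\omega(x)$ |
| (E) | $4\alpha$ | $\delta_x$ | $\omega(x-1)+\omega(x)$ |

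Let $Q(\omega)=\frac12\sum_{x,y}J(x-y)\omega(x)\omega(y)$. Let $\mu$ be the Gibbs measure with weight $e^{-Q}$, obtained as the limit with zero boundary conditions. Put
$$s^2=\lim_{n\to\infty}n^{-1}\operatorname{Var}_\mu(g_1+\dots+g_n).$$
For (S), the spins are independent and $s^2=\sum_kk^2e^{-\beta k^2/2}\big/\sum_ke^{-\beta k^2/2}$.

The **stationary initial condition** is defined as follows. Take $\omega_0\sim\mu$ and an independent uniform sign $\sigma_0$, and set $X_{-1}=-\sigma_0$. Define $\ell_0$ by the case $n=0$ of
$$\ell_n(y)-\ell_n(y-1)=g_y(\omega_n)-\sigma_n\mathbf 1\big\{\{y-1,y\}=\{X_{n-1},X_n\}\big\}.\tag{1}$$
For (E), also set $\eta_0=2\omega_0-\sigma_0\delta_0$.

To describe the limit, let $\mathcal W_{x,h}(y)$, $y\ge x$, be the Brownian web, that is, coalescing standard Brownian motions started from all points $(x,h)$. For $x<x'$, say that $(x,h)$ precedes $(x',h')$ if $\mathcal W_{x,h}(x')<h'$, and follows it otherwise. Let $\mathfrak T(z)$ be the signed area of the set of points between $0$ and $z$ in this order. The *stationary TSRM* is the continuous curve $(\mathfrak X,\mathfrak H)$ that is at $z$ at time $\mathfrak T(z)$ whenever $\mathfrak T(z)>0$. See [TW, §10], [Du, §2] and [Mar].

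**Theorem.** *For (S) and (E) with the stationary initial condition, $0<s<\infty$ and*
$$\left(\frac{X_{\lfloor nt\rfloor}}{(n/s)^{2/3}},\ \frac{H_{\lfloor nt\rfloor}}{(s^2n)^{1/3}}\right)_{t\ge0}\Longrightarrow(\mathfrak X(t),\mathfrak H(t))_{t\ge0}$$
*in the topology of locally uniform convergence. All moments at fixed times converge. In particular,*
$$EX_n^2\sim s^{-4/3}E[\mathfrak X(1)^2]\,n^{4/3}.$$

This proves the conjecture of [ETW] in the stationary regime, over its whole parameter range and at the site-repulsion endpoint. Stationarity is essential to the proof, and the zero initial profile is not treated.

### Method

One step of the proof parallels the bookkeeping of Dolgopyat and Kosygina [DK] for excited walks. They charge the interaction to the sites of the range. Each new site contributes a fixed mean amount, so the compensator of the walk is a constant times the range. They control the range through the local time profile.

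Here the interaction at a site is never used up, but similar bookkeeping works for a covariance. Section 3 constructs a sum of essentially orthogonal terms, one per newly visited site, whose covariance with the local time is a constant times the expected range. This shows that profiles at different heights decorrelate.

Section 4 proves that information travels at almost bounded speed when time is measured in local time. This replaces the missing Markov property. Sections 5 and 6 deduce a joint Ray–Knight theorem and invert it, in the spirit of [NR, KP, KMMP].

Viewing self-repelling walks as lifted Monte Carlo chains is an idea of [Mag, METK, EL]. A similar time-reversal symmetry appears in [TTV]. We also use the point-shift principle of Mecke and Thorisson and a Doeblin splitting.

## 2. The stationary process

Fix $r\ge1$ with $J$ supported in $[-r,r]$.

**Lemma 1.** *The measure $\mu$ is a stationary Markov chain of order $r$, invariant under reflection and under $\omega\mapsto-\omega$. The joint law of $\omega|_{(-\infty,0]}$ and $\omega|_{[n,\infty)}$ is within $Ce^{-cn}$ of the product law in total variation. Moreover $0<s<\infty$, and*
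$$E_\mu e^{\sum t_x\omega(x)}\le e^{C\sum t_x^2}.\tag{2}$$

*Proof.* By the Fejér–Riesz theorem, for some $c>0$ and real $P_i$,
$$Q(\omega)=\frac c2\sum_x\omega(x)^2+\frac12\sum_x\Big(\sum_{i=0}^rP_i\,\omega(x+i)\Big)^2.$$
Grouping spins into blocks of length $r$ gives a transfer matrix with strictly positive entries bounded by $e^{-c(|u|^2+|u'|^2)/4}$. It is Hilbert–Schmidt. By Jentzsch's theorem its normalised powers converge exponentially fast, in Hilbert–Schmidt norm, to a positive rank-one projection. This gives existence, stationarity, the Markov property and, by Cauchy–Schwarz, the mixing bound. The symmetries hold in finite volume.

To get (2) in finite volume, complete the square. By Poisson summation, a shifted Gaussian lattice sum is largest at zero shift.

Mixing and (2) show that $s$ exists and is finite. Given the spins outside $(r+1)\mathbb Z$, the remaining spins are independent and nondegenerate. Hence $s>0$. ∎

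Put $\sigma_n=X_n-X_{n-1}$. We call $S_n=(X_n,\sigma_n,\omega_n)$ the *state* and let it evolve as follows. From $(x,\sigma,\omega)$ the walk goes *straight*, to $(x+\sigma,\sigma,\omega)$, with probability
$$p=\big(1+e^{Q(\omega)-Q(\omega-\sigma v_x)}\big)^{-1}.$$
Otherwise it *turns*, to $(x-\sigma,-\sigma,\omega-\sigma v_x)$.

Both moves preserve (1). In (E) they also preserve $\eta_n=2\omega_n-\sigma_n\delta_{X_n}$. The log-odds of turning are
$$\begin{aligned}
\text{(S):}\quad&\beta\sigma(\omega(x)+\omega(x+1))-\beta=\beta\sigma(\ell(x+1)-\ell(x-1)),\\
\text{(E):}\quad&4\sigma(\alpha*\omega)(x)-2\alpha(0)=2\sigma(\alpha*\eta)(x).
\end{aligned}$$
So this chain realises the two walks.

We repeatedly use that **a step at $x$ reads only the spins in $[x-r,x+r]$ and changes only spins in $\{x,x+1\}$.** The law of $(X,\ell)$ is invariant under spatial reflection.

**Lemma 2.**

(a) *The chain $(\sigma_n,\omega_n(X_n+\cdot))$ is stationary and ergodic. Extend the process to $n\in\mathbb Z$. Read backwards, $(X_{n-1},-\sigma_n,-\omega_n)$ is a copy of the same stationary process, with profile $-\ell_n$, up to translation.*

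(b) *Almost surely, $n\mapsto(X_n,H_n)$ is a bijection $\mathbb Z\to\mathbb Z^2$. Write $\tau$ for its inverse. For each $z\in\mathbb Z^2$, the process recentred at time $\tau(z)$ and at the point $z$ has the original law.*

(c) *Start from $(b+1,+1,\omega)$ with $\omega\sim\mu$, and stop on arrival at $b$. The final configuration agrees with $\omega$ on $(-\infty,b]$. Given these spins, it has the same conditional law as $\omega$.*

*Proof.* (a) Let $\pi$ be the product of the uniform law on signs and $\mu$. The map $(\sigma,\omega)\mapsto(-\sigma,\omega-\sigma v_0)$ is an involution. A step chooses between the two points of its orbit in proportion to their $\pi$-weights. This choice is $\pi$-reversible, and it is followed by a shift that preserves $\pi$. This proves stationarity. The reversal statement follows because the involution commutes with $(\sigma,\omega)\mapsto(-\sigma,-\omega)$.

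An invariant function is unchanged by straight steps, so it is constant for each $\sigma$, by ergodicity of $\mu$. Turns force the two constants to agree.

(b) Suppose $\nu$ is an integer-valued function of the stationary sequence, $\vartheta$ is the time shift, and $n\mapsto n+\nu\circ\vartheta^n$ is almost surely a bijection. Then $\vartheta^\nu$ preserves the law, since
$$E[F\circ\vartheta^\nu]=\sum_kE[F;\ \nu\circ\vartheta^{-k}=k]=EF.\tag{3}$$

By Atkinson's theorem [At], the partial sums of an integrable, centred, stationary ergodic integer sequence return to zero infinitely often. So every visited site is revisited infinitely often, in both time directions.

Apply (3) to the next return to the current site. The law of $\ell(y)-\ell(0)$ is then the same at every visit to $0$. As $\ell(0)\to\infty$, every $y$ must be visited. This proves bijectivity. Now (3) applies to $\nu=\tau(z)$.

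(c) Apply (3) to the next crossing of the edge just crossed, which is in the opposite direction. The final configuration therefore has law $\mu$. The excursion changes no spin in $(-\infty,b]$, which gives the conditional statement. ∎

Define the *Ray–Knight curves* by
$$\Phi_{x,y}(h)=\ell_{\tau(x,h)}(y).$$
They are nondecreasing in $h$. For $x<y<y'$,
$$\Phi_{x,y'}=\Phi_{y,y'}\circ\Phi_{x,y},\qquad \tau(x,h)<\tau(y,k)\iff\Phi_{x,y}(h)\le k.\tag{4}$$
The first identity holds because the profile on $[y,\infty)$ does not change until the next visit to $y$. By (1),
$$\Phi_{0,y}(0)=\sum_{x=1}^yg_x(\omega_0)+\mathbf 1\{\sigma_0=-1\}\qquad(y\ge1).\tag{5}$$
Thus $E\Phi_{x,y}(h)=h+\frac12$ for $y>x$.

**Scales.** Let $N$ be large. Omitting integer parts, set
$$d=N^{0.27},\quad m=N^{0.46},\quad B=N^{0.51},\quad K=N^{0.53},\quad w=N^{0.9},\quad\Lambda=(\log N)^{2/3}.$$
A quantity is *negligible* if it is $O(N^{-q})$ for every $q$. We write $\varepsilon_N$ for such quantities. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

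By (1), (2), Lemma 2(b) and a union bound, w.o.p.
$$|\omega_{\tau(z)}(y)|\le\Lambda,\qquad|\ell_{\tau(z)}(y)-\ell_{\tau(z)}(y')|\le\Lambda\sqrt{|y-y'|}\tag{6}$$
for all $z\in[-N^2,N^2]^2$ and $|y|,|y'|\le N^2$. Note that $e^{C\Lambda}=N^{o(1)}$.

## 3. One contribution from each new site

Fix $L\ge2r+2$ and a bounded function $\varphi$ of the spins in $[-L,L]$. Let $\varphi_y$ be its translate to $y$, and put
$$\varphi_y^*(\omega)=\varphi_y(\omega-v_y)e^{Q(\omega)-Q(\omega-v_y)},\qquad f_y=\varphi_y-\varphi_y^*.$$
A change of variables gives
$$E_\mu[\varphi_y^*(\omega)F(\omega-v_y)]=E_\mu[\varphi_y(\omega)F(\omega)].\tag{7}$$
This also holds conditionally on the spins to the left of $y$.

Fix $k\ge1$. For $L<y<w$, let $T_y$ be the first positive time at which the walk is at $y-L$. Set
$$E_y=\{T_y<\tau(0,k)\}\cap\{|\omega_{T_y}(x)|\le\Lambda\text{ for }y-L-r\le x\le y-L\}.$$
All estimates in this section are uniform in $k$.

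**Lemma 3.** *There is a random variable $M$ such that:*

1. *$E[MF]=0$ for every square-integrable function $F$ of $S_{\tau(0,k)}$;*
2. *$E[MG]=\sum_yE[\mathbf 1_{E_y}f_y(\omega_0)G]$ for every square-integrable function $G$ of $S_0$;*
3. *$EM^2\le N^{o(1)}\sum_yP(E_y)+\varepsilon_N$.*

*Proof.* Let $\mathcal P_y$ be generated by $\sigma_0$, the initial spins to the left of $y$, and the path on $[0,T_y]$. This path reads no spin in $[y,\infty)$. So, given $\mathcal P_y$, those spins have their conditional law under $\mu$. The event $E_y$ is $\mathcal P_y$-measurable. So is $\omega_{T_y}-\omega_0$, which is supported in $(-\infty,y-L]$.

Consider two possible episodes starting at $T_y$.

- **Long episode.** The walk goes straight to $y+L+1$, makes an arbitrary excursion until it returns to $y+L$, and then goes straight to $y-L-1$.
- **Short episode.** The walk goes straight to $y$, turns, and goes straight to $y-L-1$.

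Let $W_y$ be the indicator of the long episode divided by the product of the transition probabilities of its $4L+2$ prescribed steps. Define $W_y'$ likewise for the short episode. Weighting by $W_y$ or $W_y'$ amounts to forcing the prescribed steps. Put
$$\xi_y=\mathbf 1_{E_y}\big(W_y\varphi_y(\omega_0)-W'_y\varphi_y^*(\omega_0)\big),\qquad M=\sum_y\xi_y.$$
Both weights have conditional mean one given $S_0$ and the path up to $T_y$. This proves assertion 2.

The two episodes end at the same site, with the same direction. The short episode leaves the spins
$$(\omega_0-v_y)+(\omega_{T_y}-\omega_0).$$
The long episode leaves $\omega'+(\omega_{T_y}-\omega_0)$, where $\omega'$ is obtained from $\omega_0$ by an excursion to the right of $y+L$. Here we use that the excursion reads no spin altered before $T_y$.

Under the forced dynamics, Lemma 2(c) shows that $\omega'$ and $\omega_0$ have the same law given $\mathcal P_y$. Also $\varphi_y(\omega')=\varphi_y(\omega_0)$. Hence (7) yields
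$$E[\xi_yF]=0\tag{8}$$
whenever $F$ is a function of $\mathcal P_y$ and of the sequence of states from the end of the episode onwards. On $E_y$ the episode ends no later than $\tau(0,k)$ and contains no step at $0$. This proves assertion 1.

Let $y'>y+2L$. The variable $\xi_y$ is determined by $\mathcal P_{y'}$ and by the steps at sites $\le y+L$, with their probabilities. None of these steps belongs to an episode at $y'$. So (8) gives $E[\xi_y\xi_{y'}]=0$.

Finally, use one factor of the weight to force the steps and bound the other factor. This gives
$$E\xi_y^2\le E\Big[\mathbf 1_{E_y}\exp\Big(C\Lambda+C\sum_{|x-y|\le L+r}\big(|\omega_0(x)|+|\omega'(x)|\big)\Big)\Big],$$
where $\omega_0$ and $\omega'$ both have law $\mu$. Split according to whether all these spins are bounded by $\Lambda$, and use (2). We get $E\xi_y^2\le N^{o(1)}P(E_y)+\varepsilon_N$. This proves assertion 3 and justifies the integrations above. ∎

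Put
$$\Delta_k=\Phi_{0,w}(k)-k-\tfrac12,\qquad\kappa(k)=E[\Delta_0\Delta_k].$$
The sequence $(\Delta_k)$ is stationary, centred and sub-Gaussian on the scale $\sqrt w$. Also $\kappa(0)\sim s^2w$.

**Lemma 4.**

(a) *For $k\ge1$,*
$$E(\Delta_k-\Delta_0)^2\ge N^{-o(1)}\,w\,P\big(\Phi_{0,w}(k)\ne\Phi_{0,w}(0)\big)-\varepsilon_N.$$

(b) *For fixed $\delta>0$, the set $\{k\ge0:|\kappa(k)|>\delta w\}$ is covered by $N^{o(1)}$ intervals of length $m$.*

*Proof.* (a) Take $\varphi=1$. By (5), adding $v_y$ to $\omega_0$ increases $\Delta_0$ by $2$. Lemma 3 and (7) give the identity announced in the introduction:
$$E[M(\Delta_k-\Delta_0)]=2\sum_yP(E_y).$$
By Cauchy–Schwarz and assertion 3,
$$\sum_yP(E_y)\le N^{o(1)}E(\Delta_k-\Delta_0)^2+\varepsilon_N.$$
If $\Phi_{0,w}(k)\neq\Phi_{0,w}(0)$, the walk visits $w$ between times $0$ and $\tau(0,k)$. On (6), every $E_y$ then occurs, since $T_y=\tau(y-L,\ell_0(y-L))$. This proves (a).

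(b) *Step 1: approximating $\Delta_0$ by a sum of the $f_y$.* For a centred local function $u\in L^4(\mu)$ with translates $u_y$, define
$$[u]=\limsup_{n\to\infty}n^{-1/2}\Big\|\sum_{y=1}^nu_y\Big\|_2.$$
Then $[u-u_y]=0$. If $u$ depends on $n$ consecutive spins, mixing gives $[u]\le C\sqrt n\,\|u\|_4$. Let $V$ be the $[\cdot]$-closure of the linear space of all $f_0$, as $L$ and $\varphi$ vary. We claim that $g_0\in V$.

Suppose $\Gamma$ is finite and $E_\mu[uF]=0$ for every $F\in L^{4/3}$ invariant under adding $v_x$, $x\in\Gamma$. Then $u\in V$. To see this, work with functions of the spins in a large fixed window. By (7), any $F$ annihilating all $\varphi_x-\varphi_x^*$, $x\in\Gamma$, is invariant. By Hahn–Banach, $u$ lies in their $L^4$-closed span.

For (S), take $\Gamma=\{0\}$ and $u=\omega(0)+\omega(1)$. The map $\omega\mapsto\omega-uv_0$ replaces $(\omega(0),\omega(1))$ by $(-\omega(1),-\omega(0))$. It preserves $\mu$ and every invariant $F$, and it changes the sign of $u$. So $u\in V$, and hence $g_0\in V$.

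For (E), take $\Gamma=[1,n]$ and $u=\sum_{x\in\Gamma}\omega(x)-\bar u$, where
$$\bar u=\sum_{x\in\Gamma}E_\mu\big[\omega(x)\,\big|\,\omega|_{\Gamma^c}\big].$$
Then $u\in V$. By Lemma 1, the joint law of $\omega(x)$ and $\omega|_{\Gamma^c}$ is within $Ce^{-c\operatorname{dist}(x,\Gamma^c)}$ of the product law. With (2), this gives $\|\bar u\|_4\le C$. Since $\bar u$ depends on $n+2r$ consecutive spins, $[2u/n-g_0]\le C/\sqrt n$. The claim follows.

Let $\Sigma_k=\sum_{L<y<w}f_y(\omega_{\tau(0,k)})$. By the claim and Lemma 2(b), we can fix $\varphi$ so that for large $N$ and all $k$,
$$|\kappa(k)-E[\Delta_0\Sigma_k]|\le\delta w/2.$$

*Step 2: a reverse martingale.* Let $0\le k_1<\dots<k_n$ belong to the set in (b), with $k_{i+1}-k_i\ge m$. Put
$$G_i=E\big[\Delta_0\,\big|\,(S_{\tau(0,k_i)+t})_{t\ge0}\big].$$
This is a reverse martingale, so $\sum_i\|G_i-G_{i+1}\|_2^2\le Cw$. By the strong Markov property, $G_i$ is a function of $S_{\tau(0,k_i)}$.

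Apply Lemma 3, recentred at $(0,k_i)$, with $k=k_{i+1}-k_i$. Since $m>2\Lambda\sqrt w$, (6) shows that all the $E_y$ occur w.o.p. Therefore
$$\delta w/2\le|E[G_i\Sigma_{k_i}]|\le|E[M(G_i-G_{i+1})]|+\varepsilon_N\le N^{o(1)}\sqrt w\,\|G_i-G_{i+1}\|_2+\varepsilon_N.$$
Each squared increment is thus at least $N^{-o(1)}w$, so $n\le N^{o(1)}$. A greedy covering finishes the proof. ∎

## 4. The speed of propagation

Put $R=r+1$, $\theta=N^{-0.01/R}$ and $j_*=\lfloor K/(2R)\rfloor$.

Realise each step with a fresh uniform variable $U$, going straight if $U\le p$. Call the step *marked* if $U\le\min(p,\theta)$. Given the trajectory, straight steps are marked independently with probability $\min(1,\theta/p)$. A straight step has the same $p$ when read backwards. So Lemma 2(a) and (b) remain true with marks.

Let $b_j=jR$, $I_j=(b_{j-1},b_j]$ and $\rho_0=0$. From time $\rho_{j-1}$, wait until the walk arrives in $I_j$. Then *test* its steps until one is unmarked or $R$ have been marked.

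- If a tested step is unmarked, set $\chi_j=0$ and let $\rho_j$ be the time at which that step starts.
- Otherwise the walk has crossed $I_j$. Set $\chi_j=1$ and let $\rho_j$ be the time of its return to $b_j$.

**Lemma 5.** *W.o.p., $\ell_{\rho_{j_*}}(b_{j_*}+1)\ge6B$.*

*Proof.* First consider the modified process in which $p$ is replaced by $\max(p,\theta)$ at the tested steps with $j\le j_*$. Its trajectory law is absolutely continuous with respect to the original one, so the times $\rho_j$ are finite. Its $\chi_j$ are independent Bernoulli$(\theta^R)$ variables.

Define $\omega^\circ=\omega_0$ on $(-\infty,0]$ and $\omega^\circ=\omega_{\rho_{j-1}}$ on $I_j$. Let $\mathcal H_j$ be generated by:

- $\chi_1,\dots,\chi_j$ and the restriction of $\omega^\circ$ to $(-\infty,b_j]$;
- the position, the direction and the spins in $(-\infty,b_j]$ at time $\rho_j$.

We claim that, given $\mathcal H_j$, the spins of $\omega_{\rho_j}$ to the right of $b_j$ have the law of $\mu$ conditioned on the values of $\omega^\circ$ in $(b_j-r,b_j]$.

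This holds for $j=0$. Assume it for $j-1$, and reveal $\omega^\circ$ on $I_j$. Until the walk arrives in $I_j$, it reads nothing to the right of $b_j$ and leaves the last $r$ spins of $I_j$ unchanged. The marks in the test are independent of the spins, and marked steps change no spin. This proves the claim if $\chi_j=0$. If $\chi_j=1$, the ensuing excursion preserves the conditional law, by Lemma 2(c).

It follows that $\omega^\circ$ has law $\mu$ on $(-\infty,b_{j_*+1}]$. Writing $e_j=\ell_{\rho_j}(b_j+1)$, formula (1) gives
$$e_j-e_{j-1}=\sum_{y=b_{j-1}+2}^{b_j+1}g_y(\omega^\circ)+2\chi_j.$$
When $\chi_j=1$, one extra unit comes from the marked step at $b_j$. The other comes from the correction in (1) at the return.

By (2), the total contribution of the $g_y$ is at most $\Lambda\sqrt K=o(B)$ in absolute value, w.o.p. Also $\sum_{j\le j_*}\chi_j\ge cN^{0.52}$ w.o.p. This proves the lemma for the modified process. The same formula shows that w.o.p. all its tested steps occur at heights in $[-N,N]$.

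Run both processes with the same uniform variables. They agree until a tested step with $p<\theta$. On the event (6) for the original process, $p\ge e^{-C\Lambda}>\theta$ at all points of $[-N,N]^2$. So they agree w.o.p. ∎

For nonnegative times, arrange the uniform variables in independent *stacks*, using $U(x,i)$ at the $i$-th visit to $x$. The walk is then a function of $\sigma_0$, the initial spins and the stacks.

**Lemma 6.** *Let $-N\le b\le-2K$. Consider two runs, each with the stationary law, whose initial spins and stacks agree at all sites $\le b+K$. W.o.p., the steps of the first run at sites $\le b$ during $[0,\tau(b+1,4B))$ form an initial segment of the steps of the second run at those sites.*

*Proof.* Put $u_0=\tau(b+1,4B)$, which is positive on (6). Apply the construction above to the first run, read backwards from $u_0$. Its blocks now have endpoints $b_j=b_0+jR$, where $b_0=X_{u_0-1}\in\{b,b+2\}$. Set $u_j=u_0-\rho_j$. By Lemmas 2 and 5 and by (6), w.o.p.
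$$\ell_{u_{j_*}}(b_{j_*}+1)\le4B+\Lambda-6B<\ell_0(b_{j_*}+1).$$
Hence $u_{j_*}<0$.

In forward time, the steps in $[u_j,u_{j-1})$ form three consecutive groups, possibly empty:

1. steps to the right of $b_j$, ending with an arrival at $b_j$;
2. marked steps in $I_j$;
3. steps at sites $\le b_{j-1}$.

Say that the runs *match at level $j$* if their spins and visit counts agree on $(-\infty,b_j]$, and either both walkers are to the right of $b_j$ or they have the same position and direction.

Each group preserves matching, if the second run is advanced appropriately. In group 1, let it run until it too arrives at $b_j$. Nothing in $(-\infty,b_j]$ changes. In group 2, both runs use the same stack entries, which are at most $\theta$. Both go straight provided $p\ge\theta$ in the second run. This holds on its own event (6), since the visit counts involved are at most $5B$. In group 3, both runs read the same spins and stack entries.

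Choose $j\le j_*$ with $u_j\le0<u_{j-1}$. At time $0$ the runs match at level $j$, since $b_j\le b+K<0$. When the first run reaches time $u_{j-1}$, the positions and directions agree, so the runs match at level $j-1$. Induction down to $u_0$ proves the lemma. ∎

We can now compare the curves with compositions of independent maps.

**Proposition 7.** *Fix $A$. For $|j|w\le AN$, let $\Phi_j$ be the restriction of $\Phi_{(j-1)w,jw}$ to $[-B,B]$. On an enlarged probability space there are maps $\Psi_j:\mathbb Z\to\mathbb Z$ and a filtration $(\mathcal G_j)$ such that:*

- *$\Phi_j$ and $\Psi_j$ are $\mathcal G_j$-measurable;*
- *$\Psi_j$ has the law of $\Phi_{0,w}$ and is independent of $\mathcal G_{j-1}$;*
- *w.o.p., for every $j$ there is $\gamma_j$ with $|\gamma_j|\le d$ and*
$$\Psi_j(h-d)\le\Phi_j(h)+\gamma_j\le\Psi_j(h+d)\qquad(|h|\le B).\tag{9}$$

*Proof.* Fix one block and translate it to $[0,w]$. Let $\mathcal L$ be the collection of the earlier maps $\Phi_i$. Use the stack construction starting from $\tau_*=\tau(2K,-2B)$.

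Let $\mathcal D_-$ consist of the direction at $\tau_*$ and the spins and stacks at sites $\le2K$. Let $\mathcal D_+$ consist of the spins and stacks at sites $\ge3K$. By Lemma 1, these are independent up to negligible total variation error. Put
$$\zeta=\ell_{\tau_*}(3K)+2B,\qquad\mathcal R(h)=\Phi_{5K,w}(h+\zeta)-\zeta\quad(|h|\le5B/4).$$

By (6), w.o.p. all points with $|x|\le3AN$ and $|h|\le3B/2$ are visited after $\tau_*$ and before both $\tau(1,2B)$ and $\tau(5K-1,2B)$. On this event, $\mathcal L$ is computed from $\ell_{\tau_*}|_{(-\infty,0]}$, which is determined by $\mathcal D_-$, and from the order of the steps at sites $\le0$ up to $\tau(1,2B)$.

By Lemma 6, two conditionally independent runs given $\mathcal D_-$ yield the same $\mathcal L$ w.o.p. So $\mathcal L$ equals a function of $\mathcal D_-$ w.o.p., namely its conditionally most likely value.

Likewise, $\ell_{\tau_*}-\zeta$ on $[3K,\infty)$ is determined by $\mathcal D_+$. The mirror image of Lemma 6 shows that $\mathcal R$ equals a function of $\mathcal D_+$ w.o.p.

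Thus the law of $(\mathcal L,\mathcal R)$ is within negligible distance of a product law. By maximal coupling, there is a copy $(\mathcal R',\zeta',\Psi)$ of $(\mathcal R,\zeta,\Phi_{0,w})$ that is independent of $\mathcal L$ and has $\mathcal R'=\mathcal R$ w.o.p.

Let $d_0=\lceil2\Lambda\sqrt{5K}\rceil$, so that $2d_0\le d$. By (4) and (6), w.o.p.
$$\mathcal R(h-d_0)\le\Phi_{0,w}(h)-\zeta\le\mathcal R(h+d_0)\qquad(|h|\le B+d).$$
The same holds for the copy. Comparing the two gives (9), with $\gamma=\zeta'-\zeta$.

For each $j$ we now have a joint law of $((\Phi_i)_{i\le j},\Psi_j)$ under which $\Psi_j$ is independent of $(\Phi_i)_{i<j}$. Given the walk, sample the $\Psi_j$ independently from their conditional laws given $(\Phi_i)_{i\le j}$. Then $\mathcal G_j=\sigma(\Phi_i,\Psi_i:i\le j)$ has the required properties. ∎

## 5. The joint Ray–Knight theorem

Define upper and lower *envelopes* by
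$$Y_j^\pm=\Psi_j(Y_{j-1}^\pm)\pm2d.\tag{10}$$
Assume (9), and consider curves that stay in $[-B,B]$. By monotonicity:

- a curve lying in $[Y^-_j+d,\,Y^+_j-d]$ at the site $jw$ has the same property at all later multiples of $w$;
- all such curves coalesce exactly as soon as $\Psi_j(Y^-_{j-1})=\Psi_j(Y^+_{j-1})$.

This leads to a *gap chain* $D_j\ge0$ with a parameter $e\in\{0,4d\}$. Given $D_j=l>0$, sample $O$ with the law of $\Phi_{0,w}(l)-\Phi_{0,w}(0)$. Set $D_{j+1}=O+e$ if $O>0$, and $D_{j+1}=0$ otherwise. Zero is absorbing. Note that
$$EO=l,\qquad\operatorname{Var}O=2(\kappa(0)-\kappa(l)),$$
and that $O-l$ is sub-Gaussian on the scale $\sqrt w$, uniformly in $l$. Put $n_0=\lfloor N/w\rfloor$.

**Lemma 8.** *Let $D_0=k\le3B$. For fixed $A,\delta>0$ and large $N$,*
$$E\#\{j\le An_0:D_j>0,\ |\kappa(D_j)|>\delta w\}\le N^{0.08},\tag{11}$$
$$P(D_{n_0}>0)\le C\big(kN^{-1/2}+N^{-0.02}\big).\tag{12}$$

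*Proof.* Let $I$ be an interval of length $m$. Choose a convex $\psi$ with $0\le\psi'\le3m$ whose second derivative is the indicator of the $m$-neighbourhood of $I$. By Jensen's inequality, $\psi(D_j)$ is a submartingale.

Since $|O-D_j|\le m$ w.o.p., Lemma 4(a) shows that on $\{D_j\in I\}$,
$$E[\psi(D_{j+1})-\psi(D_j)\mid D_j]\ge N^{-o(1)}w\,P(D_{j+1}>0\mid D_j)-\varepsilon_N.$$
The total expected increase of $\psi(D_j)$ is at most $3m(k+Cdn_0)\le CN^{0.97}$. Hence
$$E\#\{j\le An_0:D_j\in I,\ D_{j+1}>0\}\le N^{0.07+o(1)}.$$
Sum over the intervals of Lemma 4(b), and add one for the absorbing step. This proves (11).

For (12), we may assume $k\le\sqrt N$. Let $\nu$ be the first exit time from $(0,\sqrt N)$, capped at $n_0$. Put $k'=k+4dn_0$. Then $ED_\nu\le k'$. The tail bound on the increments gives
$$P(D_\nu\ge\sqrt N)\le k'/\sqrt N,\qquad ED_\nu^2\le2k'\sqrt N+\varepsilon_N.$$
Take $\delta=s^2/4$. At each step before $\nu$ that is not counted in (11), $D_j^2$ increases in conditional mean by at least $s^2w$. At the other steps its conditional mean does not decrease. Thus
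$$E\nu\le Ck'\sqrt N/w+N^{0.08}.$$
Now use $P(D_{n_0}>0)\le P(D_\nu\ge\sqrt N)+E\nu/n_0$. ∎

Applying (12) to the envelopes gives, for all $k\ge1$,
$$P\big(\Phi_{0,N}(k)\ne\Phi_{0,N}(0)\big)\le C\big(kN^{-1/2}+N^{-0.02}\big).\tag{13}$$

For $z=(x,h)\in\mathbb R^2$, write $z^N=(\lfloor xN\rfloor,\lfloor sh\sqrt N\rfloor)$.

**Proposition 9.** *For finitely many points $z_i=(x_i,h_i)$, the curves*
$$y\mapsto\frac{\ell_{\tau(z_i^N)}(\lfloor yN\rfloor)}{s\sqrt N},\qquad y\ge x_i,$$
*converge jointly in law, locally uniformly, to coalescing standard Brownian motions started from the $z_i$.*

*Proof.* Fix a window $[-AN,AN]$. By (6), w.o.p. the curves stay in $[-B,B]$ and oscillate by less than $m$ on each block.

Start the chain $Y^i_j=\Psi_j(Y^i_{j-1})$ at the first multiple of $w$ to the right of $x_iN$, from height $\lfloor sh_i\sqrt N\rfloor$. Start envelopes (10) at distance $2m$ above and below it. W.o.p. they enclose both $Y^i$ and the true curve.

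The difference of the envelopes is a nonnegative submartingale with mean at most $4m+Cdn_0=o(\sqrt N)$. By Doob's inequality it suffices to prove convergence for the $Y^i$.

Each $Y^i_j-j/2$ is a $(\mathcal G_j)$-martingale with independent increments distributed as $\Delta_0$. These have variance $(s^2+o(1))w$ and fourth moment $O(w^2)$. The drift is $O(n_0)=o(\sqrt N)$. So the rescaled family is tight. In any subsequential limit, each coordinate is a standard Brownian motion and a martingale in the joint filtration.

By monotonicity, the difference of two coordinates has constant sign. Being a continuous martingale, it stays at zero once it gets there.

Before the limit, the absolute difference of two chains is a gap chain with $e=0$, and its initial value is at most $3B$ w.o.p. Their predictable covariation increases by $\kappa(D_j)$ at each step. By (11), for every $\delta>0$,
$$E\sum_j|\kappa(D_j)|\mathbf 1\{D_j>0\}\le C\delta N+CwN^{0.08}=C\delta N+o(N).$$
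Stop when the gap first falls below $\epsilon\sqrt N$, pass to the limit, and let $\delta$ and then $\epsilon$ tend to zero. Any two limiting coordinates have zero covariation until they meet. Lévy's characterisation, applied between successive starting and meeting times, identifies the limit. ∎

## 6. Moments and convergence of the walk

**Proposition 10.** *For every $p\ge1$ and $n\ge1$,*
$$E\max_{0\le i\le n}|X_i|^p\le C_pn^{2p/3},\qquad E|H_n|^p\le C_pn^{p/3}.$$

*Proof.* Fix an integer $q\ge1$ and let $n\le N^{3/2}$. Let $T$ be the hitting time of $2qN$, and put $k=\lceil4n/N\rceil+m$. For $1\le i\le q$, let $\Gamma_i$ be the set of multiples of $w$ in $[(2i-2)N,(2i-1)N)$.

Suppose that $T\le n$ and that (6) and (9) hold. The function $\ell_T-\ell_0$ has total mass at most $n$ and oscillates by less than $m$ on each block. So at least a third of the points $x\in\Gamma_i$ satisfy $\ell_T(x)-\ell_0(x)\le k$.

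For such $x$, the curve from $(x,\ell_0(x)+k)$ lies above $\ell_T$. It is therefore strictly above $\ell_0$ on $[x,2qN)$. Hence the following event $F_x$ occurs: the gap chain of the envelopes started at $x$ from $\ell_0(x)-d$ and $\ell_0(x)+k+d$ survives $n_0$ steps.

In defining $F_x$, compute $\ell_0(x)$ by composing the maps $\Phi_j$, and use the value $0$ if this composition leaves $[-B,B]$. Then $F_x\in\mathcal G_{x/w+n_0}$, and (12) gives
$$P(F_x\mid\mathcal G_{x/w})\le C(nN^{-3/2}+N^{-0.02}).$$
Apply Markov's inequality to $\prod_{i=1}^q\big(|\Gamma_i|^{-1}\sum_{x\in\Gamma_i}\mathbf 1_{F_x}\big)$ and condition successively. This yields
$$P(T\le n)\le C_q(nN^{-3/2}+N^{-0.02})^q.$$
Taking $N=\lambda n^{2/3}$ and using reflection,
$$P\Big(\max_{0\le i\le n}|X_i|\ge2q\lambda n^{2/3}\Big)\le C_q\lambda^{-0.02q}\qquad(\lambda\ge1).$$
Since $q$ is arbitrary, the first bound follows.

If the walk stays in $(-y,y)$ up to time $n$, then $\ell_n(y)=\ell_0(y)$, so
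$$|H_n|\le|\ell_0(y)|+\max_{|x|\le2y}|\ell_n(X_n+x)-\ell_n(X_n)|.$$
By stationarity, (2) and dyadic chaining, the right side has $L^p$ norm at most $C_p\sqrt y$ for every $p$. Take $y=\lceil\lambda n^{2/3}\rceil$. Then $P(|H_n|>\lambda n^{1/3})$ decays faster than every power of $\lambda$, uniformly in $n$. ∎

**Proof of the Theorem.** Put $N=(n/s)^{2/3}$, so that $n=sN^{3/2}$. Let $Z^N(t)$ be the linear interpolation of the rescaled pair in the Theorem. By stationarity of the increments, Proposition 10 and Kolmogorov's criterion, $(Z^N)$ is tight in $C([0,\infty),\mathbb R^2)$. Proposition 10 also gives uniform integrability of all powers. It remains to identify the limit.

Let $T^N(z)=\tau(z^N)/n$. Each lattice point is visited once and has rescaled area $1/n$. So $T^N(z)$ is the signed rescaled area visited between times $0$ and $\tau(z^N)$.

*This region stays bounded in probability.* By (2), if $k=A'\sqrt N$ with $A'$ large, then with high probability
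$$\tau(0,-k)\le\tau(z^N)\le\tau(0,k).$$
Apply (13) and its mirror image at the scale $AN$, with $A\gg A'^2$. With high probability the walk stays in $[-AN,AN]$ between $\tau(0,-k)$ and $\tau(0,k)$. Its heights lie between the profiles at these two times, which are $O(\sqrt N)$ in probability on this window.

*The areas converge.* Within a fixed box, the area of the region can be estimated by sampling independent uniform points. The mean square error tends to zero with the sample size, uniformly in $N$. By (4) and Proposition 9, the order in which finitely many such points are visited converges to their Brownian web order; ties have probability zero. Letting the box grow, we obtain
$$(T^N(z_i))_{i\ge1}\Longrightarrow(\mathfrak T(z_i))_{i\ge1}.$$
Here the $z_i$ are independent standard Gaussian points of $\mathbb R^2$, independent of the walk, and the convergence holds jointly with $(z_i)$.

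*The areas determine the curve.* Take a joint subsequential limit with $Z^N\Rightarrow Z$. Since the walk is at $z_i^N$ at time $\tau(z_i^N)$,
$$Z(\mathfrak T(z_i))=z_i\quad\text{whenever }\mathfrak T(z_i)>0.\tag{14}$$
For $0<t<t'$, the set $\{z:T^N(z)\in[t,t']\}$ has area $t'-t+o(1)$. By tightness it lies in a fixed box with high probability. So the probability that it contains one of $z_1,\dots,z_l$ tends to one as $l\to\infty$, uniformly in large $N$.

Hence the positive times $\mathfrak T(z_i)$ are almost surely dense in $[0,\infty)$, and (14) determines the continuous curve $Z$. The stationary TSRM satisfies (14) by definition. Therefore $Z$ has the law of $(\mathfrak X,\mathfrak H)$. ∎
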